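\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Special Lagrangian blowups]{A short proof of the existence of special Lagrangian blowups in Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li and Sz\'ekelyhidi proved that if a singularity of the Lagrangian mean curvature flow has a tangent flow which is an integrable multiplicity one special Lagrangian cone with smooth link, then it has a nontrivial special Lagrangian type II blowup asymptotic to that cone. We give a short proof. The new step is to apply Huisken's formula on the product of the flow with itself, which shows that the scale invariant mean curvature is summable over dyadic scales. The same argument proves that the tangent flow is unique, in every dimension and whether or not the link is connected.
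\end{abstract}

\maketitle

\section{Introduction}

This paper is about the relation between two ways of magnifying a singularity of the Lagrangian mean curvature flow (LMCF). Tangent flows describe the length scale $\sqrt{-t}$, while type II blowups describe the much smaller scale at which the singularity is resolved. Comparing them matters for two reasons.

\begin{enumerate}
\item The programme of Thomas--Yau \cite{TY} and Joyce \cite{Joyce} calls for surgeries along the flow, and these are to be modelled on type II blowups.
\item By Neves \cite{Neves}, the tangent flows of a graded LMCF are unions of special Lagrangian cones. Classification theorems for special Lagrangians with a given asymptotic cone become applicable once that cone is known to be the tangent flow.
\end{enumerate}

\subsection{Previous works}

Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} treated tangent flows given by two transverse planes in $\C^2$. Li--Sz\'ekelyhidi \cite[Theorem 2]{LS} constructed a nontrivial blowup asymptotic to the tangent flow for integrable cones in all dimensions, and this is the theorem that we reprove. Their argument combines the spectral theory of the drift heat equation on the cone, elliptic and parabolic three annulus lemmas, a non-concentration estimate, and bounds for the Lagrangian potential. Chang--Qiu--Zhang \cite{CQZ} recently carried this scheme over to rational flows with a pair of planes as tangent flow. Examples of singularities whose tangent flow has disconnected link were constructed by Stolarski--Su \cite{SS}.

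\subsection{Main results}

We work under the following assumptions.

\begin{enumerate}
\item $L_t$, $t\in[-1,0)$, is a properly immersed LMCF in $\C^n$, $n\geq 2$, whose Lagrangian angle $\theta$ and area ratios are uniformly bounded. It is singular at $(0,0)$, that is, its curvature is unbounded in every spacetime neighbourhood of this point.
\item One tangent flow at $(0,0)$ is a multiplicity one special Lagrangian cone $W_0=\bigcup_j V_j$ with smooth link. The $V_j$ are the cones over the components of the link, and each of them is integrable (Definition~\ref{def:int}).
\end{enumerate}

We rotate so that $W_0$ has angle zero. As in \cite[Section 2.4]{LS}, the convergence in (2) includes the angle: for some $\sigma_i\to0$,
\begin{equation}\label{eq:tangent}
\sigma_i^{-1}L_{-\sigma_i^2}\to W_0 \text{ as measures},\qquad
\int_{\sigma_i^{-1}L_{-\sigma_i^2}}\theta^2e^{-|x|^2/4}\to0 .
\end{equation}

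\begin{thm}\label{thm:blowup}
Let $t_i\uparrow 0$. Along a subsequence there are points $y_i\to0$ and scales $\varrho_i=o(\sqrt{-t_i})$ such that the flows $\varrho_i^{-1}(L_{t_i+\varrho_i^2t}-y_i)$ converge to a static special Lagrangian current $L_\infty$ of multiplicity one. The tangent cone of $L_\infty$ at infinity is $W_0$, and $L_\infty$ is not a translate of $W_0$. If the $L_t$ are exact, then so is $L_\infty$.
\end{thm}

Exactness of $L_\infty$ means, as in \cite{LS}, that the Liouville form is exact on its regular set. Theorem~\ref{thm:blowup} contains \cite[Theorem 2]{LS}. In addition the times may be prescribed, and exactness is needed only for the last assertion. On the way we prove the following.

\begin{thm}\label{thm:unique}
The cone $W_0$ is the only tangent flow at $(0,0)$. As $t\uparrow0$, the $L_t$ converge smoothly in a punctured neighbourhood of the origin to the graph of a normal vector field $v$ over $W_0$, and $|x|^{-1}|v|+|\nabla v|\to0$ as $x\to0$.
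\end{thm}

For exact flows this is \cite[Theorems 6 and 8]{LS} when the link is connected or $n=2$. For disconnected links and $n\geq3$ it appears to be new, even for two planes; see \cite[Remark 1.3]{CQZ}.

\begin{remark}
In \cite{LS} the existence of Lawlor neck blowups, and the exclusion of stable cones with connected link, are deduced from Theorem~\ref{thm:blowup} and from classification results for the static object $L_\infty$. We do not reprove these classifications. For pairs of planes, versions that need no exactness are now given in \cite[Theorem 1.1]{LW} and \cite[Theorem 1.2]{CQZ}.
\end{remark}

\subsection{Outline of the proofs}

We choose the blowup as in \cite{LS}, at the scale where the Gaussian area has dropped by a small fixed amount. At each larger dyadic scale the flow is close to some cone. The difficulty is that there are unboundedly many such scales, so the cone might drift. To exclude this it suffices to show that $|x^\perp|/|x|$ is summable over the scales on one time slice, whereas the usual monotonicity formulas only give square summability. We take two steps.

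The first is elliptic. On a time slice, the sum of $|x^\perp|/|x|$ over the scales is bounded by its largest term plus the sum of $|x||H|$. This is a version with a forcing term of the classical arguments of Allard--Almgren \cite{AA} and Simon \cite{Simon}; compare also Edelen \cite{Edelen}. Integrability enters only through Lemma~\ref{lem:link}.

The second step is the new one: the sum of $|x||H|$ is bounded by the size of $\theta$. The function $\theta(x)-\theta(y)$ solves the heat equation on $L_t\times L_t$, so
$$
\int_{L_t\times L_t}|\theta(x)-\theta(y)|\,\rho(x)\rho(y)
$$
is nonincreasing, where $\rho$ is the backward heat kernel. This quantity is \emph{linear} in $\theta$, and it dissipates on the set $\{\theta(x)=\theta(y)\}$, which always contains the diagonal. Each scale therefore costs a definite multiple of $|x||H|$, rather than of its square. It does not matter that $\theta$ may be close to different constants on different sheets, which is the main obstacle in \cite{LSS,LS}. Doubling the variables in an $L^1$ estimate is familiar from Kruzhkov's work \cite{Kruzhkov}, and the summability is analogous to the finite total variation of symmetric consensus dynamics, see Hendrickx--Tsitsiklis \cite{HT}.

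\subsection{Organisation}

Section~\ref{sec:prelim} contains background on cones, compactness and graphicality. The two steps above are carried out in Sections~\ref{sec:slice} and~\ref{sec:flow}, and the theorems are deduced in Section~\ref{sec:main}. No result of \cite{LS} is used.

\section{Preliminaries}\label{sec:prelim}

Let $\omega$ and $\Omega$ be the standard symplectic and holomorphic volume forms of $\C^n$. A \emph{special Lagrangian current} is a locally integral current without boundary calibrated by $\Re\Omega$. We write $A_{r,s}=\{r\le|x|\le s\}$, we let $\Sigma$ be the link of $W_0$, and $|\Sigma|$ denotes its volume. Constants $C,c>0$ depend only on $W_0$ and on the bound $\Lambda$ in \eqref{eq:Lambda} below.

\subsection{Special Lagrangian cones}

Let $V$ be one of the $V_j$, with link $\Sigma_V$. The cones near $V$ are the images of the maps $f_v(x)=x+v(x)$, where $v$ is a normal vector field on $V$, homogeneous of degree one. We measure $v$ by its restriction to $\Sigma_V$.

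\begin{definition}\label{def:int}
The cone $V$ is \emph{integrable} if for every harmonic function $u$ on $V$, homogeneous of degree two, there are special Lagrangian cones $f_{v_s}(V)$ of angle zero with $s^{-1}\iota_{v_s}\omega\to du$ as $s\to0$.
\end{definition}

The convergence is in $C^1$ on the link, and then by elliptic regularity it is smooth. Let $\mathcal V(v)$ be the volume of the link of $f_v(V)$, and set
$$
\F(v)=\big(f_v^*\omega,\ f_v^*\Im\Omega\big).
$$
This is a pair of homogeneous forms on $V$, which we also measure along $\Sigma_V$. The Sobolev space $H^n(\Sigma_V)$ is an algebra, and $H^{n+1}\subset C^1$. So $\F:H^{n+1}\to H^n$ is a polynomial map, and $\mathcal V$ is smooth near $0\in H^{n+1}$.

\begin{lemma}\label{lem:link}
If $\norm{v}_{H^{n+1}}$ is small, then $\big|\mathcal V(v)-|\Sigma_V|\big|\le C\norm{\F(v)}_{H^n}^2$.
\end{lemma}

\begin{proof}
In terms of $\alpha=\iota_v\omega$, the derivative of $\F$ at $0$ is $Dv=(d\alpha,\pm d{*}\alpha)$, see McLean \cite{McLean}. Interior estimates for $d+d^*$ on an annulus in $V$ give $\norm{v}_{H^{n+1}}\le C(\norm{Dv}_{H^n}+\norm{v}_{L^2})$. Hence $D$ has closed range and a finite dimensional kernel $\mathcal K$, and $\norm w_{H^{n+1}}\le C\norm{Dw}_{H^n}$ for $w\in\mathcal K^\perp$. If $v\in\mathcal K$, then by Cartan's formula $\alpha=du$ with $u=\frac12\alpha(x)$, and $u$ is harmonic and homogeneous of degree two.

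Let $\Pi$ be the orthogonal projection onto the range of $D$. By the analytic implicit function theorem, the small solutions of $\Pi\F(v)=0$ are $v=\Psi(\xi)$ for small $\xi\in\mathcal K$, where $\Psi$ is analytic, $\Psi(0)=0$ and $\Psi(\xi)-\xi\in\mathcal K^\perp$. We claim that $\F\circ\Psi\equiv0$; this step is as in Adams--Simon \cite{AS}. If not, let $P$ be the first nonzero homogeneous term of its Taylor series, and choose $\xi$ with $P(\xi)\ne0$. Integrability gives zeros $v_s=s\xi+o(s)$ of $\F$. Then $v_s=\Psi(s\xi+o(s))$, so $0=\F(v_s)=s^{\deg P}(P(\xi)+o(1))$, a contradiction.

Thus each $\Psi(\xi)$ defines a special Lagrangian cone, and so it is a critical point of $\mathcal V$. In particular $\mathcal V\circ\Psi\equiv|\Sigma_V|$. Write a given small $v$ as $\Psi(\xi)+w$ with $w\in\mathcal K^\perp$. Then $\F(v)=Dw+O(\norm v\norm w)$, so $\norm w\le C\norm{\F(v)}$. Since $\Psi(\xi)$ is critical, $|\mathcal V(v)-\mathcal V(\Psi(\xi))|\le C\norm w^2$.
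\end{proof}

\subsection{Monotonicity and compactness}

By a \emph{flow} we mean a smooth proper family of Lagrangian immersions of a manifold $M$, moving with velocity $H=J\nabla\theta$, such that $\Omega|_{L_t}=e^{i\theta}d\mathrm{vol}$, $\partial_t\theta=\Delta\theta$ and
\begin{equation}\label{eq:Lambda}
|\theta|\le\Lambda,\qquad |L_t\cap B_r(x)|\le\Lambda r^n\quad\text{for all }x,r,t .
\end{equation}
Volumes and integrals are taken on $M$. The bound $\Lambda$ is that of the flow in assumption (1), and is unchanged by translation and parabolic rescaling. Let
$$
\rho_{x_0,t_0}(x,t)=(4\pi(t_0-t))^{-n/2}e^{-\frac{|x-x_0|^2}{4(t_0-t)}},\qquad
\Theta(x_0,t_0;r)=\int_{L_{t_0-r^2}}\rho_{x_0,t_0}.
$$
We abbreviate $\rho=\rho_{0,0}$ and $\Theta(r)=\Theta(0,0;r)$. For a special Lagrangian current $T$ we write $\Theta(T;x_0,r)$ for the same integral over $T$, and we put $\Theta_0=\Theta(W_0;0,1)$. We use three standard results.

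\emph{Huisken's formula} \cite{Huisken,Ecker}. On a proper mean curvature flow with bounded area ratios, of any dimension, let $f\ge0$ be smooth and bounded with $(\partial_t-\Delta)f\le-g\le0$. Then for $t_1<t_2<t_0$,
\begin{equation}\label{eq:huisken}
\int_{L_{t_2}}f\rho_{x_0,t_0}+\int_{t_1}^{t_2}\!\!\int_{L_t}g\,\rho_{x_0,t_0}\,dt\le\int_{L_{t_1}}f\rho_{x_0,t_0}.
\end{equation}
In particular $\Theta(x_0,t_0;r)$ is nondecreasing in $r$, and it is at least $1$ if $x_0\in L_{t_0}$.

\emph{Monotonicity for minimal currents.} The ratio $\Theta(T;x_0,r)$ is nondecreasing in $r$, and it agrees at two radii only if $T$ is a cone about $x_0$. Its limit as $r\to0$ is the density, which is at least $1$ on the support of $T$.

\emph{White's theorem} \cite{White}, in the following form. Suppose that smooth proper mean curvature flows in an open set $U$, defined for $t$ in an interval $I$, converge as measures, uniformly in $t$, to a fixed smooth submanifold with multiplicity one. Then they converge smoothly, as one-sheeted graphs, on compact subsets of $U$, uniformly for $t\in I$ bounded away from $\inf I$. The right endpoint need not belong to $I$.

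For the flow in assumption (1), formula \eqref{eq:huisken} with $f=\theta^2$ bounds the value of $\theta^2$ at a point $(x,t)$ of the flow by $\int_{L_{-\sigma_i^2}}\theta^2\rho_{x,t}$. Letting $(x,t)\to(0,0)$ and then $i\to\infty$, we obtain from \eqref{eq:tangent}
\begin{equation}\label{eq:angle}
\sup\{|\theta|: |x|\le r,\ -r^2\le t<0\}\to0\quad\text{as }r\to0 .
\end{equation}
Also, $\Theta(r)$ decreases to $\Theta_0$ as $r\to 0$. Because of \eqref{eq:angle}, we only need an easy case of Neves's compactness theorem \cite{Neves}.

\begin{lemma}\label{lem:compact}
Let $L^i_t$ be flows on a bounded interval $I$ such that $\theta\to0$ uniformly on $B_R\times I$ for each $R$. Along a subsequence, $L^i_t$ converges to a special Lagrangian current $T$ independent of $t$, as currents and as measures, uniformly in $t\in I$. The Gaussian ratios converge to those of $T$. For $t$ bounded away from $\inf I$, limits of points of $L^i_t$ lie in the support of $T$, and the convergence is smooth near the points where $T$ is smooth with multiplicity one.
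\end{lemma}

\begin{proof}
For a cutoff function $\chi\geq 0$ on $\C^n$, the heat equation, the identity $|\nabla\theta|=|H|$ and the Cauchy--Schwarz inequality give
$$
\frac d{dt}\int\chi^2\theta^2\le-\int\chi^2|H|^2+5\int\theta^2|D\chi|^2 .
$$
So $\int_I\int_{B_R}|H|^2\to0$. Since $\frac d{dt}\int_{L_t}\psi=\int_{L_t}\iota_Hd\psi$ for a test form $\psi$, the Federer--Fleming compactness theorem gives a limit current $T$ that is the same for all $t$. As $\cos\theta\to1$, lower semicontinuity of mass gives
$$
\lim\int_{L^i_t}\chi=T(\chi\Re\Omega)\le\int\chi\,d\norm T\le\lim\int_{L^i_t}\chi .
$$
Thus $T$ is calibrated and the measures converge. By \eqref{eq:Lambda} the Gaussian ratios converge too. If $x$ is a limit of points of the flows, then $\Theta(T;x,r)\ge1$ for all small $r$, so $x$ lies in the support of $T$. The last claim is White's theorem.
\end{proof}

\subsection{Graphicality}

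We call $L$ an \emph{$\epsilon$-graph} over $W_0$ on an annulus if its part in the annulus is the graph, covered once, of a normal vector field $v$ over the corresponding annular region of $W_0$, with $|x|^{j-1}|\nabla^jv|\le\epsilon$ for $0\le j\le n+3$. We fix a small $\epsilon_0>0$ depending on $W_0$. In particular we require that a plane can be an $\epsilon_0$-graph over $V_j$ only if $V_j$ is itself a plane.

\begin{definition}
A flow defined for $t\in[-100,0]$ is
\begin{itemize}
\item \emph{$\epsilon$-close} at scale $1$ if, on $A_{1/8,8}$ and for all $t\in[-64,0]$, $L_t$ is an $\epsilon$-graph over $W_0$ and $|\theta|\le\epsilon$;
\item \emph{$\delta$-pinched} at scale $1$ if $|\theta|\le\delta$ on $B_{1/\delta}\times[-100,0]$, and both $\Theta(1)$ and $\Theta(2)$ are within $\delta$ of $\Theta_0$.
\end{itemize}
It has one of these properties at scale $r$ if $r^{-1}L_{r^2t}$ has it at scale $1$.
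\end{definition}

For such a flow we define $\Gamma_r=r^{-1}(L_0\cap\partial B_r)$, and the scale invariant quantities
\begin{equation}\label{eq:eh}
e_k^2=\int_{L_0\cap A_{2^{k-1},2^{k+1}}}\frac{|x^\perp|^2}{|x|^{n+2}},\qquad
h_k=\max_{Q_k}\ \phi^{2n+1}|x||H| .
\end{equation}
Here $\phi=1+t/|x|^2$, and $Q_k$ is the part of the flow where $2^{k-1}\le|x|\le2^{k+1}$ and $-|x|^2\le t\le0$. Note that $0\le\phi\le1$ on $Q_k$, and that $\phi=1$ on $L_0$.

\begin{lemma}\label{lem:onescale}
For each $\epsilon\in(0,\epsilon_0]$ there is $\eta(\epsilon)>0$ such that the following hold for a flow that is $\eta(\epsilon)$-pinched at scale $2^k$.
\begin{itemize}
\item[(a)] If $\Sigma$ lies in the $\eta(\epsilon)$-neighbourhood of $\Gamma_{2^{k+1}}$, then the flow is $\epsilon$-close at scale $2^k$.
\item[(b)] If the flow is $\epsilon_0$-close at scale $2^k$, then $e_k\le\epsilon$.
\end{itemize}
\end{lemma}

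\begin{proof}
We may take $k=0$. Consider counterexamples with $\eta\to0$. The limit $T$ from Lemma~\ref{lem:compact} has $\Theta(T;0,1)=\Theta(T;0,2)=\Theta_0$, so it is a cone. In case (a) its support contains $2\Sigma$, and hence $W_0$. Its density is at least $1$ along $W_0$ and $\Theta(T;0,1)=\Theta_0$, so $T=W_0$. The convergence is then smooth away from the origin, a contradiction. In case (b) the graphs $L^i_0$ converge to the cone $T$ in $C^1$ on $A_{1/2,2}$, so $e_0\to0$, again a contradiction.
\end{proof}

If a flow is $\epsilon_0$-close at scale $1$, then interior estimates bound the second fundamental form $A$ and all its derivatives on $A_{1/4,4}\times[-16,0]$. We may therefore apply linear parabolic estimates there to $\partial_t\theta=\Delta\theta$ and to
\begin{equation}\label{eq:H}
\nabla^\perp_tH=\Delta^\perp H+\langle H,A_{ij}\rangle A_{ij}.
\end{equation}

\section{Estimates for a time slice}\label{sec:slice}

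In this section we control the drift of the slices $\Gamma_r$ in terms of the mean curvature. We write $d_H$ for the Hausdorff distance.

\begin{prop}\label{prop:slice}
Suppose that a flow is $\epsilon_0$-close at the scales $2^k$, $-N\le k\le0$. Then, with $k$ ranging over these values and $C$ independent of $N$,
$$
d_H(\Gamma_{2^{-N}},\Gamma_1)\le C\Big(\max_k e_k+\sum_kh_k\Big).
$$
\end{prop}

We first consider a single scale.

\begin{lemma}\label{lem:volume}
If a flow is $\epsilon_0$-close at scale $2^k$, then
\begin{gather}
\norm H_{C^n}+\norm{x^\perp}_{C^n}\le C(e_k+h_k)\quad\text{on }2^{-k}L_0\cap A_{2/3,3/2},\label{eq:Cn}\\
\big||\Gamma_{2^k}|-|\Sigma|\big|\le C(e_k+h_k)^2.\label{eq:vol}
\end{gather}
\end{lemma}

\begin{proof}
Take $k=0$. On $A_{1/2,2}\times[-1/8,0]$ we have $\phi\ge1/2$, and so $|H|\le Ch_0$. By \eqref{eq:H}, $\norm H_{C^{n+1}}\le Ch_0$ on $L_0\cap A_{3/5,7/4}$. The tangent vector field $Jx^\perp=(Jx)^T$ is dual to the closed form $\iota_x\omega|_{L_0}$, and its divergence is $\langle Jx,H\rangle$. Interior estimates for $d+d^*$ now give \eqref{eq:Cn}.

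Let $L'$ be the component of $L_0\cap A_{2/3,3/2}$ lying over $V_j$. Multiplying $L'$ by $e^{-i\theta(p)/n}$ for some $p\in L'$ does not change volumes or the norms in \eqref{eq:Cn}, and it arranges that $\norm\theta_{C^n(L')}\le C(e_0+h_0)$. Since $|\theta(p)|\le\epsilon_0$, the cone over $\Gamma'=L'\cap\partial B_1$ is then $f_v(V_j)$ with $\norm v_{C^{n+1}}\le C\epsilon_0$. Let $u_1,\dots,u_{n-1}$ be an orthonormal basis of $T_x\Gamma'$. Adjoining $x$ gives a basis of the tangent space of the cone, and adjoining $x^T$ gives an orthogonal basis of $T_xL'$. Hence $\omega(u_l,u_m)=0$, $\omega(x,u_l)=\omega(x^\perp,u_l)$, and
$$
\Im\Omega(x,u_1,\dots,u_{n-1})=\pm|x^T|\sin\theta+\Im\Omega(x^\perp,u_1,\dots,u_{n-1}).
$$
It follows that $\norm{\F(v)}_{H^n}\le C(e_0+h_0)$. Apply Lemma~\ref{lem:link} and sum over $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slice}]
Let $\mathcal I(r)=r^{-n}\int_{L_0\cap\partial B_r}|x^T|$. Since $|x^T|^2=|x|^2-|x^\perp|^2$, Lemma~\ref{lem:volume} gives $\big|\mathcal I(2^k)-|\Sigma|\big|\le C(e_k+h_k)^2$. For $-N\le k_1<k_2\le0$, the first variation formula for the vector field $x/|x|^n$ reads
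$$
\int_{L_0\cap A_{2^{k_1},2^{k_2}}}\left(n\frac{|x^\perp|^2}{|x|^{n+2}}+\frac{\langle H,x^\perp\rangle}{|x|^n}\right)=\mathcal I(2^{k_2})-\mathcal I(2^{k_1}).
$$
Using $|\langle H,x^\perp\rangle|\le|x|^{-2}|x^\perp|^2+|x|^2|H|^2$ and $n\geq2$, we obtain
\begin{equation}\label{eq:hole}
\sum_{k_1<l<k_2}e_l^2\le C_1\Big(e_{k_1}^2+e_{k_2}^2+\sum_{k_1\le l\le k_2}h_l^2\Big).
\end{equation}

Put $q=C_1/(C_1+1)$, and fix an integer $K\geq1$ with $(2K+1)q^{K/2}\le1/2$. For $k$ with $[k-K,k+K]\subset[-N,0]$, let
$$
S_j=\sum_{|l-k|\le j}e_l^2,\qquad \mathcal H=\sum_{|l-k|\le K}h_l^2 .
$$
For $1\le j\le K$, \eqref{eq:hole} gives $S_{j-1}\le C_1(S_j-S_{j-1}+\mathcal H)$, that is, $S_{j-1}\le q(S_j+\mathcal H)$. Therefore $e_k^2=S_0\le q^KS_K+K\mathcal H$, and
$$
e_k\le q^{K/2}\sum_{|l-k|\le K}e_l+\sqrt K\sum_{|l-k|\le K}h_l .
$$
Sum this over all such $k$. At most $2K$ indices are left out, and the first term on the right is absorbed by the choice of $K$. We find
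\begin{equation}\label{eq:l1e}
\sum_ke_k\le C\Big(\max_ke_k+\sum_kh_k\Big).
\end{equation}

Finally, along the integral curves in $L_0$ of $|x|^2x^T/|x^T|^2$, the function $\log|x|$ increases at unit rate, and $x/|x|$ moves with speed $|x^\perp|/|x^T|\le2|x^\perp|/|x|$. By \eqref{eq:Cn},
$$
d_H(\Gamma_{2^{-N}},\Gamma_1)\le2\int_{2^{-N}}^1\max_{L_0\cap\partial B_r}\frac{|x^\perp|}{|x|}\,\frac{dr}r\le C\sum_k(e_k+h_k),
$$
and \eqref{eq:l1e} completes the proof.
\end{proof}

\section{Summability estimate along the flow}\label{sec:flow}

The goal of this section is to show that the flow stays close to the same cone for as long as its Gaussian ratio stays close to $\Theta_0$. This plays the role of \cite[Proposition 31]{LS}, but needs none of the alternative hypotheses made there.

\begin{prop}\label{prop:nodrift}
For each $\epsilon\in(0,\epsilon_0]$ there is $\delta=\delta(\epsilon)>0$ with the following property. Suppose that a flow is $\delta$-pinched and $\delta$-close at scale $1$, and that $\Theta(r_0)\ge\Theta_0-\delta$ for some $r_0\in(0,1]$. Then it is $\epsilon$-close at every scale $2^k\in[r_0,1]$. In particular $L_0$ is an $\epsilon$-graph over $W_0$ on $A_{r_0,1}$.
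\end{prop}

The key estimate is the following. It assumes no regularity near the origin beyond the bounds \eqref{eq:Lambda}.

\begin{prop}\label{prop:sum}
Suppose that a flow is $\epsilon_0$-close at the scales $2^k$, $-N\le k\le0$, and that $|\theta|\le\delta$ on $B_{1/\delta}\times[-100,0]$ for some $0<\delta\le1/8$. Then $\sum_{k=-N}^0h_k\le C\delta$, with $C$ independent of $N$.
\end{prop}

\begin{proof}
\emph{Step 1: the product flow.} The product $L_t\times L_t\subset\C^{2n}$ is a mean curvature flow with bounded area ratios, and its backward heat kernel is $\rho(x)\rho(y)$. The function $w=\theta(x)-\theta(y)$ solves the heat equation on it, and $|\nabla w|^2\ge|H(x)|^2$. For $0<a\le\delta$ let $f=\sqrt{w^2+a^2}$. Then
$$
(\partial_t-\Delta)f=-\frac{a^2|\nabla w|^2}{(w^2+a^2)^{3/2}}\le-\frac{|H(x)|^2}{3a}\mathbf 1_{\{|w|\le a\}} .
$$
At time $-4$ the Gaussian integral of $f\le a+|\theta(x)|+|\theta(y)|$ is at most $C\delta$, by the hypothesis and \eqref{eq:Lambda}. So \eqref{eq:huisken} gives
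\begin{equation}\label{eq:product}
\frac1a\int_{-4}^0\int_{(L_t\times L_t)\cap\{|w|\le a\}}|H(x)|^2\rho(x)\rho(y)\,dt\le C\delta .
\end{equation}
Let $g_k$ be the contribution to the left hand side from the set where $2^{k-2}\le|x|\le2^{k+2}$ and $t\ge-16\cdot4^k$. Each point lies in at most five of these sets, so $\sum_{k<0}g_k\le C\delta$, with $C$ independent of $a$. Like $h_k$, the quantity $g_k$ is scale invariant.

\emph{Step 2: the cost of one scale.} We claim that if $a$ is small enough, then
\begin{equation}\label{eq:claim}
h_k\le\tfrac14(h_{k-1}+h_{k+1})+Cg_k\qquad\text{for }-N<k<0,
\end{equation}
with $C$ independent of $a$. Fix $k$. We may assume that $h_k>0$ and $h_{k\pm1}\le4h_k$, since otherwise there is nothing to prove. Rescale by $2^{-k}$, so that $1/2\le|x|\le2$ on $Q_k$. Let $(p,t_p)$ be a point of $Q_k$ at which the maximum in \eqref{eq:eh} is attained, and let $\phi_p>0$ and $\mu>0$ be the values of $\phi$ and $|H|$ there. Write $U_s\subset M$ for the geodesic ball of radius $s$ about $p$ at time $t_p$, and $P_s=U_s\times[t_p-s^2,t_p]$. Since the curvature is bounded, for small $s$ the induced metrics on $U_s$ are uniformly equivalent over this time interval.

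Let $s_0=c_0\phi_p$, with $c_0$ a small constant. As $\phi$ is uniformly Lipschitz, we have $\phi\ge\phi_p/2$ and $1/4\le|x|\le4$ on $P_{s_0}$. So $P_{s_0}\subset Q_{k-1}\cup Q_k\cup Q_{k+1}$, where $\phi^{2n+1}|x||H|\le4h_k$. Hence $|H|\le C\mu$ on $P_{s_0}$. Interior estimates for \eqref{eq:H} give $s_0|\nabla H|+s_0^2|\nabla_tH|\le C\mu$ on $P_{s_0/2}$. Therefore, for $s=c_1\phi_p$ with a smaller constant $c_1$,
\begin{equation}\label{eq:comparable}
\mu/2\le|H|\le2\mu\quad\text{on }P_s .
\end{equation}

Now let $t\in[t_p-s^2,t_p-s^2/2]$. Then $t\ge-16$, and
$$
-t\ge-t_p+\tfrac12s^2\ge\tfrac14(1-\phi_p)+\tfrac12c_1^2\phi_p^2\ge c .
$$
So $\rho\ge c$ on $U_s$ at time $t$. By \eqref{eq:comparable}, the oscillation of $\theta(\cdot,t)$ on $U_s$ is at most $Cs\mu$. Suppose that $a\le s\mu$. Then we can partition $U_s$ into $\ell\le Cs\mu/a$ sets $E_1,\dots,E_\ell$, on each of which $\theta(\cdot,t)$ oscillates by at most $a$. By the Cauchy--Schwarz inequality,
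$$
\big|(U_s\times U_s)\cap\{|w|\le a\}\big|\ge\sum_j|E_j|^2\ge\frac{|U_s|^2}\ell\ge\frac{c\,s^{2n-1}a}\mu .
$$
Integrating over these times, and using \eqref{eq:comparable} again, we obtain
$$
g_k\ge\frac ca\cdot s^2\cdot\mu^2\cdot\frac{s^{2n-1}a}\mu=c\,s^{2n+1}\mu\ge c\,h_k .
$$
There are only finitely many $k$, and $s,\mu$ do not depend on $a$, so a single $a>0$ works for all of them. This proves \eqref{eq:claim}.

\emph{Step 3: summation.} Adding the inequalities \eqref{eq:claim} gives
$$
\sum_{k=-N}^0h_k\le h_{-N}+h_0+\frac12\sum_{k=-N}^0h_k+C\delta .
$$
The gradient estimate for $\partial_t\theta=\Delta\theta$ gives $h_{-N},h_0\le C\delta$, and the result follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nodrift}]
Let $\epsilon'\le\epsilon$ be a small number to be chosen, and let $\delta=\min\{\epsilon',\eta(\epsilon'),\eta(\epsilon),1/8\}$, with $\eta$ from Lemma~\ref{lem:onescale}. By the monotonicity of $\Theta(r)$, the flow is $\delta$-pinched at every scale in $[r_0,1]$. It is $\epsilon$-close at scale $1$.

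Suppose inductively that it is $\epsilon$-close at the scales $2^k$, $-N\le k\le0$, and that $2^{-N-1}\ge r_0$. Lemma~\ref{lem:onescale}(b) gives $e_k\le\epsilon'$ for these $k$. By Propositions~\ref{prop:slice} and~\ref{prop:sum}, and the $\delta$-closeness at scale $1$,
$$
d_H(\Gamma_{2^{-N}},\Sigma)\le d_H(\Gamma_{2^{-N}},\Gamma_1)+C\delta\le C(\epsilon'+\delta)\le2C\epsilon' .
$$
The constant does not depend on $N$, so we may choose $\epsilon'$ at the outset with $2C\epsilon'\le\eta(\epsilon)$. Lemma~\ref{lem:onescale}(a) then shows that the flow is $\epsilon$-close at scale $2^{-N-1}$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

We return to the flow in assumptions (1) and (2). For a sequence $\sigma_i\to0$ we write $L^i_t=\sigma_i^{-1}L_{\sigma_i^2t}$, and $\Theta^i$ for its Gaussian ratios. By \eqref{eq:angle}, Lemma~\ref{lem:compact} applies to $L^i_t$ on every bounded interval of negative times. Any limit is a static cone, because $\Theta^i(0,0;r)\to\Theta_0$ for all $r$.

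\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Take the sequence $\sigma_i$ in \eqref{eq:tangent}, so that the limit is $W_0$. Let $\epsilon\le\epsilon_0$ and $\delta=\delta(\epsilon)$. By Lemma~\ref{lem:compact} we can fix $i$ such that, for every $\tau\in(-1,0)$, the flow $t\mapsto L^i_{\tau+t}$ is $\delta$-pinched and $\delta$-close at scale $1$. For any fixed $r_0\in(0,1]$,
$$
\lim_{\tau\uparrow0}\Theta^i(0,\tau;r_0)=\Theta^i(0,0;r_0)\ge\Theta_0,
$$
so Proposition~\ref{prop:nodrift} applies when $\tau$ is near $0$. Letting $\tau\uparrow0$ and then $r_0\to0$, we see that for every $k\le0$ and every $t\in[-64\cdot4^k,0)$, $L^i_t$ is an $\epsilon$-graph over $W_0$ on $A_{2^{k-3},2^{k+3}}$.

Hence every tangent flow is a cone that is an $\epsilon$-graph over $W_0$. The curvature bounds on these annuli also give smooth convergence as $t\uparrow0$ in the punctured ball of radius $\sigma_i$, to an $\epsilon$-graph. Since $\epsilon$ is arbitrary, both assertions follow.
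\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $\sigma_i=\sqrt{-t_i}$. By Theorem~\ref{thm:unique}, $L^i_t\to W_0$. We have $\Theta_0>1$, since otherwise $W_0$ would be a plane and $(0,0)$ would be a regular point by White's theorem. Fix $\kappa>0$ with $\kappa\le\delta(\epsilon_0)$ and $\kappa<\Theta_0-1$.

\emph{Step 1: the centres and scales.} These are chosen essentially as in \cite[Section 6]{LS}. Write $\Theta^i(x,r)=\Theta^i(x,-1;r)$, which is continuous, and nondecreasing in $r$. Let
$$
r_i=\inf\Big\{r\in(0,1]:\ \max_{|x|\le1}\Theta^i(x,r)\ge\Theta_0-\kappa\Big\}.
$$
Since $\Theta^i(0,r)\to\Theta_0$ for each $r$, we have $r_i\to0$. By compactness there is $x_i\in\overline B_1$ with $\Theta^i(x_i,r)\ge\Theta_0-\kappa$ for all $r>r_i$. At any limit point of the $x_i$, the density of $W_0$ is at least $\Theta_0-\kappa>1$, so $x_i\to0$. Thus the flows $t\mapsto L^i_{t-1}-x_i$ converge to $W_0$, and Proposition~\ref{prop:nodrift} gives the following for each $\epsilon\le\epsilon_0$.
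\begin{itemize}
\item[($*$)] For all large $i$, if $r\in(0,1]$ and $\Theta^i(x_i,r)\ge\Theta_0-\delta(\epsilon)$, then $L^i_{-1}-x_i$ is an $\epsilon$-graph over $W_0$ on $A_{r,1}$.
\end{itemize}
With $\epsilon=\epsilon_0$ this applies to every $r\in(r_i,1]$.

\emph{Step 2: $r_i>0$ for large $i$.} Suppose that $r_i=0$ along a subsequence. Following \cite{LS}, we separate the flow into sheets. By ($*$), $L^i_{-1}-x_i$ is an $\epsilon_0$-graph on $\{0<|x|\le1\}$. In a tiny ball about $x_i$, the smooth proper immersion $L^i_{-1}$ consists of finitely many discs through $x_i$. These remain connected when their centres are removed, so they correspond bijectively to the $V_j$. The tangent plane of the $j$th disc is an $\epsilon_0$-graph over $V_j$, so $V_j$ is a plane. Moreover, the preimage in $M$ of $\overline B_1(x_i)$ at time $-1$ is a disjoint union of compact pieces $M^i_j$, one for each $V_j$.

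Follow these pieces for $t\in[-1,0)$. Away from the origin the flows converge smoothly to $W_0$, uniformly in $t$, so their velocity tends to zero there. Hence for large $i$ neither $\partial M^i_j$ nor the rest of $M$ enters $B_{1/2}$, and on any fixed compact subset of $B_{1/2}\setminus\{0\}$ the piece $M^i_j$ continues to be exactly the sheet over $V_j$. By \eqref{eq:Lambda} no mass concentrates at the origin. So $M^i_j$ defines a proper flow in $B_{1/2}$ which converges, uniformly in $t$, to the plane $V_j$ with multiplicity one. White's theorem bounds the curvature of each piece near $(0,0)$, contrary to assumption (1).

\emph{Step 3: the blowup.} Let $\tilde L^i_t=r_i^{-1}(L^i_{-1+r_i^2t}-x_i)$. These are the rescalings in the statement, with $y_i=\sigma_ix_i$ and $\varrho_i=\sigma_ir_i$. By \eqref{eq:angle} and Lemma~\ref{lem:compact}, a subsequence converges for all $t\in\R$ to a special Lagrangian current $L_\infty$. The definition of $r_i$ and continuity give, for every $x\in\C^n$,
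$$
\Theta(L_\infty;x,1)=\lim_{i\to\infty}\Theta^i(x_i+r_ix,r_i)\le\Theta_0-\kappa .
$$
Therefore $L_\infty$ is not a translate of $W_0$.

By ($*$), $L_\infty$ is an $\epsilon_0$-graph over $W_0$ outside $B_2$. So any tangent cone of $L_\infty$ at infinity is a special Lagrangian $\epsilon_0$-graph, and by Lemma~\ref{lem:link} its link has volume $|\Sigma|$. It follows that $\Theta(L_\infty;0,R)\to\Theta_0$ as $R\to\infty$. Given $\epsilon\le\epsilon_0$, choose $R$ with $\Theta(L_\infty;0,R)>\Theta_0-\delta(\epsilon)$. Then ($*$) applies with $r=Rr_i$ for large $i$, and so $L_\infty$ is an $\epsilon$-graph over $W_0$ outside $B_{2R}$. As $\epsilon$ is arbitrary, the tangent cone of $L_\infty$ at infinity is $W_0$.

\emph{Step 4: multiplicity and exactness.} Since $L_\infty$ is area minimizing, its singular set has Hausdorff dimension at most $n-2$ by Almgren's theorem \cite{Almgren}. The multiplicity is constant on each component $Y$ of the regular set. Suppose that some $Y$ is bounded. The boundary of the current $Y$ is a flat $(n-1)$-chain supported in a set of zero $\mathcal H^{n-1}$-measure, so it vanishes \cite[4.1.20]{Federer}. Then $|Y|=\int_Y\Re\Omega=0$ because $\Re\Omega$ is exact, which is absurd. Thus every component meets the exterior graphical region, and has multiplicity one.

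By Lemma~\ref{lem:compact}, $\tilde L^i_0$ now converges smoothly and with one sheet near the regular set. Every loop in the regular set is therefore a smooth limit of loops in the domains of the $\tilde L^i_0$. If the $L_t$ are exact, then the Liouville form $\frac12\iota_x\omega$ has zero integral over the latter loops, and hence over the former. So $L_\infty$ is exact.
\end{proof}

\end{document}
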